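\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\p}{\partial}

\title{Finite time blow-up for the unforced Vlasov--Navier--Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the smooth force which drives the known singular solutions of the 3D Navier--Stokes equations can be exerted by a cloud of particles carried by the flow. This gives smooth, rapidly decreasing data for which the incompressible Vlasov--Navier--Stokes system, with no external force, blows up in finite time.
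\end{abstract}

\section{Introduction}

The Vlasov--Navier--Stokes system is the basic model of a thin spray, that is, of small particles which exchange momentum with a viscous fluid through friction. In $\R^3$ it reads
\begin{equation}\label{VNS}
\begin{aligned}
&\p_tf+v\cdot\nabla_xf+\operatorname{div}_v\big((u-v)f\big)=0,\\
&\p_tu+u\cdot\nabla u-\Delta u+\nabla p=\int_{\R^3}(v-u)f\,dv,\qquad \operatorname{div}u=0,
\end{aligned}
\end{equation}
where $u(t,x)$ is the velocity of the fluid and $f(t,x,v)\geq0$ is the distribution of the particles. The system is closed and dissipative: its energy $\frac12\int|u|^2+\frac12\iint|v|^2f$ does not increase.

Global weak solutions were constructed in \cite{AB} and \cite{BDGM}, and in two dimensions they are unique \cite{HMMM}. In three dimensions, global regularity and the behaviour for large times are understood for small data (see \cite{HMM}, \cite{HK} and \cite{Da}). For large data it has remained open whether smooth solutions can become singular. Breakdown results such as \cite{Ch} concern compressible versions of the model.

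\subsection{Singularities with and without a force}

Finite time singularities driven by a regular force were obtained for the Euler equations in \cite{CMZ} and for the hypodissipative Navier--Stokes equations in \cite{CMZZ}. For several inviscid equations blow-up is now known without any force (see \cite{OE} and \cite{ABC} for Euler, \cite{Zh} and \cite{Dai} for the porous media equation). With full viscosity, blow-up was proved in \cite{ON} with a smooth force and in \cite{LR} with a Gevrey force. As far as we know, the force has not been removed for any system containing the incompressible Navier--Stokes equations with constant viscosity.

We will consider smooth solutions on $[0,1)\times\R^3$ of
\begin{equation}\label{NS}
\p_tu_*+u_*\cdot\nabla u_*-\Delta u_*+\nabla p_*=F,\qquad\operatorname{div}u_*=0,
\end{equation}
with the following properties.
\begin{itemize}
\item[(a)] $F\in C^\infty([0,1]\times\R^3)$, and $u_*(t)$ and $F(t)$ are supported in a fixed ball.
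\item[(b)] All the derivatives of $F$ vanish at $(t,x)=(1,0)$.
\item[(c)] $|u_*(t,x)|\leq C(|x|+1-t)^{-A}$ for some $C$ and $A$.
\end{itemize}

\begin{theoremA}[\cite{ON}, see also \cite{LR}]
There is a solution of \eqref{NS} with properties (a), (b), (c) such that $\limsup_{t\to1}\|u_*(t)\|_{L^\infty}=\infty$.
\end{theoremA}

Properties (b) and (c) describe the particular solution built in \cite{ON}, and do not follow from the mere existence of a forced singularity. That solution is a self-similar profile concentrating at $(1,0)$, plus oscillatory corrections of polynomial size, and its residual is flat at $(1,0)$. Flatness is also stated explicitly in \cite{LR}. The bound (c) is taken from this construction rather than from the headline statements, and any value of $A$ will do.

\subsection{Main result}

\begin{theorem}\label{main}
There are a divergence-free $u_0\in C_c^\infty(\R^3)$ and a nonnegative $f_0\in\mathcal S(\R^6)$ for which \eqref{VNS} has a smooth solution on $[0,1)$, with $u(t)$ supported in a fixed ball and $f(t)\in\mathcal S(\R^6)$, such that
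$$\limsup_{t\to1}\|u(t)\|_{L^\infty}=\infty .$$
\end{theorem}

This is an immediate consequence of Theorem A and of the next result, whose proof does not use \cite{ON} or \cite{LR}.

\begin{theorem}\label{realize}
Let $u_*$ be any solution of \eqref{NS} with properties (a), (b), (c). There are a divergence-free $U\in C_c^\infty(\R^3)$, supported away from $u_*$, and a nonnegative $f_0\in\mathcal S(\R^6)$, such that $u=u_*+U$ is the fluid velocity of a smooth solution of \eqref{VNS} on $[0,1)$ with $f(0)=f_0$. For $t<1$ we have $f(t)\in\mathcal S(\R^6)$.
\end{theorem}

\begin{remark}
Strong solutions of \eqref{VNS} are unique (see for instance \cite{Da}), so the data of Theorem \ref{main} have no global strong solution.
\end{remark}

\begin{remark}
The particles are essential, and nothing is claimed about the case $f=0$. We also use that $f_0$ may contain arbitrarily fast particles, in rapidly decreasing amounts. Compactly supported $f_0$ remain an open case.
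\end{remark}

\subsection{Strategy of the proof}

We keep $u$ fixed. The drag on the right of \eqref{VNS} is then a linear function of $f_0$, and we have to make it equal to a given force, up to a gradient, with $f_0\geq0$. It has the form $j-\rho u$, where $\rho$ is the density of the particles and $j$ is their current. Particles of speed $V\gg1$ travel almost in straight lines, and they can carry a divergence-free current with a density of order $1/V$. Prescribing $j$ is thus close to inverting an X-ray transform, and $\rho u$ is a small error. Three things stand in the way of this argument.

First, no particle should come close to the singular point, where $\rho u$ is not small. The divergence-free part of $F$ need not vanish at that point, so divergence-free currents are not enough. Other currents require a density of the size of their time integral. We therefore use them only during a very short interval before the blow-up time, and send the particles along planes that miss the origin.

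Second, the particles keep pushing the fluid after they leave the support of $u$. We cancel this exterior force with particles that never meet that support. If $f$ is to decay rapidly, this is possible only when infinitely many moment conditions hold, as in the range theorem for the Radon transform \cite{He}. This is the purpose of $U$. It consists of small steady vortices, and we adjust the moments by letting particles scatter on them.

Third, each correction loses derivatives. We construct pseudo-solutions which solve the kinetic equation exactly and the momentum equation up to an error $\lambda^{-L}$. Their size is at most $\lambda^{\kappa}$ times that of the force, with $\kappa$ independent of $L$. An iteration with smoothing, in the manner of Nash \cite{Na}, then adds infinitely many of them and converges in the Schwartz class.

Fast particles have been used before in the control of kinetic equations, see \cite{Gl} and \cite{Mo}. There they are injected by a source, whereas here they are all present in the initial data.

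\subsection{Outline of the paper}

Section 2 contains the reduction to a linear problem, the construction of particle beams with a given current, and the choice of $U$. The pseudo-solution is built in Section 3. In Section 4 we sum the pseudo-solutions and prove Theorem \ref{realize}.

\section{Technical lemmas}

\subsection{Notation and preliminaries}

We begin by upgrading (c). We may assume that $A\geq1$ is an integer.

\begin{lemma}\label{derivs}
Let $d=|x|+1-t$. Under (a) and (c), $|\p_t^k\nabla^lu_*|\leq C_{k,l}\,d^{-A(1+l)-(4A+2)k}$.
\end{lemma}

\begin{proof}
Only $t\geq\frac12$ matters. On the backward parabolic cylinder of radius $r=cd^A$ at $(t,x)$ we have $|u_*|\leq C/r$. The interior estimates for bounded solutions \cite{Se}, which use only the vorticity equation, give the case $k=0$.

Assume the bound up to order $k$, for all $l$. Put $w=\p_t^{k+1}\nabla^lu_*$ and $E=A(l+5)+(4A+2)k$. Then
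$$h:=\Delta w=-\p_t^k\nabla^l\curl\curl(\Delta u_*-u_*\cdot\nabla u_*+F)$$
satisfies $|h|\leq Cd^{-E}$, and $w=\Gamma*h$, with $\Gamma$ the Newtonian kernel. This gives $|w|\leq C(1-t)^{-E}$, which suffices for $|x|\leq1-t$. Since $w$ has compact support, $h$ is orthogonal to harmonic polynomials. We may therefore subtract from $\Gamma(x-y)$ its Taylor polynomial in $y$ of degree $E-1$. The difference is at most $C|y|^E|x|^{-E}(|x|^{-1}+|x-y|^{-1})$. Hence $|w|\leq C|x|^{-E-1}$, which suffices for $|x|\geq1-t$.
\end{proof}

Next we remove the friction. Set
$$t'=1-e^{-t},\qquad v'=e^tv,\qquad g(t',x,v')=e^{-3t}f(t,x,v),\qquad b(t',x)=e^{2t}u(t,x),$$
and drop the primes. The kinetic equation becomes
\begin{equation}\label{vlasov}
\p_tg+v\cdot\nabla_xg+b\cdot\nabla_vg=0
\end{equation}
on $Q=[0,T]\times\R^3$, with $T=1-e^{-1}$. The drag becomes $(1-t)\cD[g]$, where
$$\cD[g]=j[g]-(1-t)\,b\int g\,dv,\qquad j[g]=\int vg\,dv .$$
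The singular point is now $Z=(T,0)$. These formulas keep their form when $x$, $v$ and $b$ are multiplied by the same constant, so we may assume that $u_*$ is supported in $B(0,1)$. The field $U$ will be supported in $B(z,1)$, with $z=(0,0,100)$, and there $b=(1-t)^{-2}U$. After increasing $A$, we have $A\geq2$ and
\begin{equation}\label{bbound}
|\p^\alpha b|\leq C_\alpha\big(1+\operatorname{dist}(\cdot,Z)^{-A(1+|\alpha|)}\big).
\end{equation}
We write $B=B(0,500)$ and $B'=B(0,501)$. A solution of \eqref{vlasov} with $b=0$ is called \emph{free}.

Everything below depends on a large parameter $\lambda$. The letter $\kappa$ denotes exponents that depend only on $A$, and may change from line to line. Constants $C$ are independent of $\lambda$, but they may depend on the number of derivatives and on the orders $K,L,N$ of the construction. We use the following terms.
\begin{itemize}
\item A number is \emph{moderate} if it lies in $(0,\lambda^\kappa]$.
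\item A smooth function, for $0\leq t\leq T$, is \emph{moderate} if it is supported in $|x|+|v|\leq\lambda^\kappa$ and $|\p^\alpha h|\leq C_\alpha\lambda^{\kappa(1+|\alpha|)}$ for all $\alpha$. Variables on which it does not depend are omitted.
\item $h$ is \emph{$L$-negligible} if $\lambda^Lh$ is moderate.
\item $h=\cO_{\Lambda,\Omega}(\varepsilon)$ means $|\p_t^k\p_x^\alpha h|\leq C_{k,\alpha}\,\varepsilon\,\Omega^k\Lambda^{|\alpha|}$ for all $k,\alpha$.
\end{itemize}
The numbers $\varepsilon$ and $\lambda\leq\Lambda\leq\Omega$ are always moderate, and we write $\cO(\varepsilon)$ when $\Lambda$ and $\Omega$ are clear.

Functions on $[0,T]$ are extended in time with Seeley's operator \cite{See}, at scale $1/\Omega$. This preserves the class $\cO_{\Lambda,\Omega}(\varepsilon)$, and the extension is supported within $1/\Omega$ of $[0,T]$.

We will often need a function with prescribed moments. Given $m_\beta$, $|\beta|\leq N$, with $|m_\beta|\leq\varepsilon R^{|\beta|}$, and a ball of radius $cR$ in $B(0,CR)$, there is a smooth function supported in that ball with these moments, whose derivatives of order $k$ are at most $C\varepsilon R^{-k}$ (here $R\geq1$). It depends linearly on the $m_\beta$. This follows by scaling from the case $R=1$.

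\subsection{Beams with a given current}

For $\phi$ with bounded support in time, set
$$X\phi(t,x,v)=\int_\R\phi(t+\sigma,x+\sigma v)\,d\sigma .$$
For any weight $\mu(v)$, the function $\mu X\phi$ is a free solution. In the next two lemmas the coordinates refer to an arbitrary orthonormal frame $(e_1,e_2,e_3)$. The pair $(c_0,c_2)$ is either $(1,0)$ or $(0,1)$, and
$$J_H=\big(-c_0\p_tH-c_2\p_2H,\ c_2\p_1H,\ 0\big).$$

\begin{lemma}\label{signed}
Let $V,R\geq1$ be moderate and $W=R\Lambda(\Omega+V\Lambda)$. Let $H=\cO(\varepsilon)$ be supported in $[-1,2]\times B(0,R)$, with $\int x_1^kH\,dx_1=0$ for $0\leq k<K$. There is a moderate free solution $g=\mu X\phi$ such that
$$j[g]=J_H+\cO(\lambda^{\kappa-K}\varepsilon).$$
Here $\phi=\cO(\Lambda^2\varepsilon)$ is supported in $|x_1|\leq2R\Lambda$, over the projection of $\supp H$ on the variables $(t,x_2,x_3)$. The weight is supported in $|v_1|\leq2W$, $V\leq|v_2|\leq2V$, $|v_3|\leq1$, and $|\mu|\leq CV^{-1}(c_0+c_2/V)$.
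\end{lemma}

\begin{proof}
Let $\chi$ be a cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Take $\mu=\chi(v_1/W)\nu(v_2,v_3)$, where $\nu$ is a rescaled fixed function with the stated support and size, and
$$\int\nu=c_0,\qquad\int v_2\nu=c_2,\qquad\int v_3\nu=0 .$$
Put $\phi_0=(2\pi)^{-1}|D_1|\p_1H=\cO(\Lambda^2\varepsilon)$. With the Fourier transform in $(t,x)$,
$$X\phi_0=(2\pi)^{-3}\int\widehat{\phi_0}(-v\cdot\xi,\xi)\,e^{i\xi\cdot(x-tv)}\,d\xi .$$
In the integral defining $j[\mu X\phi_0]$ we replace $v_1$ by the variable $\tau=-v\cdot\xi$. We find that this current is obtained from $H$ by the multiplier
$$\int i\xi_1\,(v_1^*,v_2,v_3)\,\chi(v_1^*/W)\,\nu\,dv_2\,dv_3,\qquad v_1^*=-\frac{\tau+v_2\xi_2+v_3\xi_3}{\xi_1}.$$
With $\chi$ replaced by $1$, this is the multiplier of $J_H$. The difference is at most $C(|\tau|+V|\xi|)$, and it vanishes unless
$$R|\xi_1|\leq3\Lambda^{-1}\big(|\tau|/\Omega+|\xi|/\Lambda\big).$$
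By hypothesis $H=\p_1^Kh$, with $h=\cO(R^K\varepsilon)$ supported in $B(0,R)$. So for every $n$,
$$|\widehat H|\leq C\varepsilon R^3(R|\xi_1|)^K\big(1+|\tau|/\Omega+|\xi|/\Lambda\big)^{-n}.$$
The difference of the currents is therefore $\cO(\lambda^\kappa\Lambda^{-K}\varepsilon)$.

Finally let $\phi=\chi(x_1/R\Lambda)\phi_0$. The kernel of $|D_1|$ is a multiple of $x_1^{-2}$ away from $0$. Since $H=\p_1^Kh$, we get $\phi-\phi_0=\cO(\Lambda^{-K}\varepsilon)$. This changes the current by $\cO(\lambda^{\kappa-K}\varepsilon)$.
\end{proof}

We now restore positivity. A \emph{beam of mass $m$} is a moderate, nonnegative free solution, supported in $|v|\geq\Lambda^3$, such that $g(\cdot,\cdot,v)=\cO(m(v))$ on $\R\times B'$, uniformly in $v$, for some function $m(v)$ with $\int m(v)\,dv\leq Cm$.

\begin{lemma}\label{beam}
Let $V\geq\Lambda^3$ be moderate. Let $H=\cO(\varepsilon)$ be supported in $\{t\in I_0,\ x_3\in I_3,\ x\in B\}$, where $I_0\subset[-1,2]$ and $I_3$ are intervals. For every $K$ there is a beam $g$ of mass
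$$m=\Lambda^4\varepsilon\,(c_0+c_2/V),$$
with speeds at most $C\Lambda(\Omega+V\Lambda)$, such that on $[0,T]\times B$
$$j[g]=J_H+\cO(\Lambda^2m)+\cO(\lambda^{\kappa-K}\varepsilon).$$
The term $\cO(\Lambda^2m)$ is absent if $I_0=[-1,2]$. Over $B'$, the beam is supported where $t$ and $x_3$ are within $2/\Lambda$ of $I_0$ and $I_3$.
\end{lemma}

\begin{proof}
Subtract from $H$ a function supported in $502<x_1<503$ with the same first $K$ moments in $x_1$. This does not change $H$ over $B'$. Apply Lemma \ref{signed} with $R=1000$, to obtain $\mu X\phi$.

Let $\Phi=\Phi_0(t)\Phi_1(x)=\cO_{\Lambda,\Lambda}(1)$ be a nonnegative cutoff equal to $1$ on $\supp\phi$. We take it supported in $|x|\leq C\Lambda$ and within $1/\Lambda$ of $I_0$ and $I_3$, with $\Phi_0=1$ on $I_0$. Let $\mu^+\geq|\mu|$ be a smooth even weight of the same size and essentially the same support. Then
$$g=\mu X\phi+C\Lambda^2\varepsilon\,\mu^+X\Phi$$
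is nonnegative if $C$ is large.

For $x\in B'$ only $|\sigma|\leq C\Lambda/|v|$ contributes to $X$. This gives the statement about the support. It also gives $m(v)=C\Lambda^3\varepsilon\mu^+(v)/|v|$, and the value of $m$ follows from $\log W\leq C\Lambda$. Since $\mu^+$ is even,
$$j[\mu^+X\Phi]=\frac12\int v\mu^+(v)\int\big(\Phi_0(t+\sigma)-\Phi_0(t-\sigma)\big)\Phi_1(x+\sigma v)\,d\sigma\,dv .$$
The difference in this formula is $\cO(\Lambda^2/|v|)$, and it is zero for $t\in[0,T]$ if $I_0=[-1,2]$.
\end{proof}

\begin{lemma}\label{deflect}
Let $g$ be a beam of mass $m$ which vanishes within distance $c\delta$ of $Z$, where $c>0$ is a constant, $\delta\leq1$ and $\Lambda\geq\delta^{-A}$. There is a moderate solution $g^b\geq0$ of \eqref{vlasov} on $Q$, vanishing within distance $c\delta/2$ of $Z$, with the following properties on $[0,T]\times B$. Its support in $(t,x)$ is within $1/\Lambda$ of that of $g$, and
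\begin{equation}\label{defl}
\int v^\alpha(g^b-g)\,dv=\cO\Big(\Lambda^2\int|v|^{|\alpha|-2}m(v)\,dv\Big).
\end{equation}
In particular $j[g^b]$ and $\cD[g^b]$ are both equal to $j[g]+\cO(\Lambda m)$.
\end{lemma}

\begin{proof}
Cut off $b$ within distance $c\delta/4$ of $Z$, and extend it in time. By \eqref{bbound} we obtain a field $\tilde b=\cO_{\Lambda,\Lambda}(\Lambda)$. Let $g^b$ be the solution of \eqref{vlasov}, with the field $\tilde b$, that equals $g$ for $t\leq-2$.

Consider the particle that would be at $(y,v)$ at time $t$ if it moved freely. Its true position and velocity are $y+Y_0$ and $v+Y_1$, where
$$Y_k(t,y)=\int_0^\infty\sigma^{1-k}\,\tilde b\big(t-\sigma,\ y-\sigma v+Y_0(t-\sigma,y-\sigma v)\big)\,d\sigma,\qquad k=0,1.$$
For $y\in B'$ only $\sigma\leq C/|v|$ contributes. Since $|v|\geq\Lambda^3$, the equation for $Y_0$ is a contraction on $\R\times B'$. Differentiating it, we obtain
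$$Y_0=\cO_{\Lambda,\Lambda}(\Lambda|v|^{-2}),\qquad Y_1=\cO_{\Lambda,\Lambda}(\Lambda|v|^{-1}).$$
This proves the claims about supports. In particular $\tilde b=b$ on the support of $g^b$ in $Q$. For $x\in B$,
$$\int v^\alpha g^b(t,x,v)\,dv=\int\frac{(v+Y_1)^\alpha\,g(t,y,v)}{\det(I+\nabla_yY_0)}\,dv,$$
where $y$ solves $y+Y_0=x$. This gives \eqref{defl}.

Each particle spends a time at most $C\Lambda^{-3}$ in the support of $\tilde b$, where $|\nabla\tilde b|\leq C\Lambda^2$. So the flow and its inverse have bounded Jacobian matrices on the relevant trajectories. By induction their derivatives of order $k$ are at most $C\lambda^{\kappa k}$. Hence $g^b$ is moderate.
\end{proof}

Far from the origin we can prescribe the current in the whole space, provided that its moments vanish.

\begin{lemma}\label{exterior}
For every $L$ there is $N$ with the following property. Let $G$ be a moderate vector field which vanishes for $|x|\leq450$, with $\int x^\beta G\,dx=0$ for $|\beta|<N$ and all $t$. Then there is a moderate free solution $g$, of either sign, which vanishes for $|x|\leq200$, $0\leq t\leq T$, and such that $G-j[g]$ is $L$-negligible.
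\end{lemma}

\begin{proof}
Choose a moderate $\Lambda=\Omega$ such that $G=\cO(\Lambda)$ is supported in $|x|\leq\Lambda$, and let $N=3K+3$.

Cover $\R^3\setminus\{0\}$ with finitely many cones, each of the form $\{x_1,x_2,x_3>|x|/2\}$ in some orthonormal frame. Split $G$ with a homogeneous partition of unity. Two overlapping cones share a ball of radius $c\Lambda$ at distance about $\Lambda/2$ from the origin. Using functions supported in these balls, we pass the moments of order less than $N$ from one piece to the next along a spanning tree. Since the total moments are zero, every piece ends with zero moments, and it is still $\cO(\Lambda^4)$. So we may assume that $G$ is supported in $[225,\Lambda]^3$.

Let $\Pi_i$ be the linear operator, acting in the variable $x_i$, that replaces a function by a combination of fixed bumps at scale $\Lambda$, supported in $[\Lambda/2,\Lambda]$, with the same moments of order at most $K$. Then $\Pi_1\Pi_2\Pi_3G=0$, and
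$$G=(1-\Pi_1)G+\Pi_1(1-\Pi_2)G+\Pi_1\Pi_2(1-\Pi_3)G .$$
The $i$-th term has vanishing moments of order at most $K$ in $x_i$. It is enough to treat a field $G$ with this property for $i=1$.

Extend $G$ in time and put
$$H_2=\p_1^{-1}G_2,\qquad H_3=\p_1^{-1}G_3,\qquad H_0=-\int_{-\infty}^t(G_1+\p_2H_2+\p_3H_3),$$
with $H_0$ cut off after $t=1$. These functions are compactly supported, and they have $K$ vanishing moments in $x_1$. Apply Lemma \ref{signed} with $V=1$ three times: to $H_0$ with $c_0=1$, to $H_2$ with $c_2=1$, and to $H_3$ with $c_2=1$ and the last two axes exchanged. The three currents add up to $G$, with an error that is $L$-negligible for $K$ large. Every particle has $x_2\geq225$ at some time in $[-1,2]$, and $|v_2|\leq2$. So it stays in $x_2>200$ for $0\leq t\leq T$.
\end{proof}

\subsection{The auxiliary vortices}

\begin{lemma}\label{vortices}
There is a divergence-free $U\in C_c^\infty(B(z,1))$ with the following properties.
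\begin{itemize}
\item[(i)] Let $P(x,\omega)$ be a polynomial vector field, homogeneous in $\omega$. Suppose that
$$\int_\R U(y+\ell\omega)\cdot P(y+\ell\omega,\omega)\,d\ell\geq0$$
for all $y$ and all unit $\omega$ with $|\omega_3|<10^{-3}$. Then $P=0$.
\item[(ii)] Let $S(x)$ be a symmetric matrix of polynomials with $\int SU\cdot\nabla q\,dx=0$ for all harmonic polynomials $q$. Then $S$ is a constant multiple of the identity.
\end{itemize}
\end{lemma}

\begin{proof}
Take a sequence of horizontal slabs, with disjoint closures, that meet $B(z,\frac12)$. In the $n$-th slab choose three finite sets $X_{n,1},X_{n,2},X_{n,3}\subset B(z,\frac12)$, each of which determines the polynomials of degree at most $n$. We take all these points at different heights. With a bump function $\varphi\geq0$, $\varphi\neq0$, put
$$U=\sum_nc_n\sum_{i=1}^3\sum_{y\in X_{n,i}}\curl\Big(\varphi\Big(\frac{x-y}{r_n}\Big)e_i\Big).$$
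We show that if $r_n$ is small, then (i) and (ii) hold for degrees at most $n$, whatever the other terms are. We then choose $c_n>0$ so small that $U$ is smooth.

There is $\eta_n>0$ such that, for $r_n$ small, a line with $|\omega_3|<\eta_n$ that meets a vortex of the $n$-th slab meets no other vortex. Suppose that the inequality in (i) holds on these lines for some $P\neq0$, along a sequence $r_n\to0$. Normalize $P$ and pass to a limit $P\neq0$. For $y\in X_{n,i}$ and $|\omega_3|<\eta_n$, the function $\nabla\varphi\cdot(e_i\times P(y,\omega))$ has nonnegative integral on every line parallel to $\omega$. Its total integral is zero, so all these line integrals vanish. Taking the Fourier transform on $\omega^\perp$, we see that $e_i\times P(y,\omega)$ is parallel to $\omega$. By the choice of $X_{n,i}$, this holds for every $y\in\R^3$ and every $i$. The three vectors $e_i\times P$ span a plane unless $P=0$, and we have a contradiction.

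For (ii), Runge's theorem for harmonic functions \cite{AG} shows that the identity holds for each vortex separately, because the vortices lie in disjoint slabs. Argue again by contradiction, with $S$ normalized in a fixed complement of the identity matrix. In the limit $e_i\cdot\curl(S\nabla q)=0$ on $X_{n,i}$ for every harmonic $q$ of degree at most $2$. Hence $\curl(S\nabla q)\equiv0$ for these $q$. Taking $q$ quadratic and centred at $y$, we find that $S(y)$ commutes with all traceless symmetric matrices. So $S=h(x)I$. Taking $q$ linear gives $\nabla h=0$, a contradiction.
\end{proof}

We fix this $U$ from now on. Let $\cP_{a,k}$ be the space of polynomials that are homogeneous of degree $a$ in $v$ and of degree $k$ in $x$. Given $N$, put
$$\cP=\bigoplus_{a\geq1,\ a+k\leq N}\cP_{a,k}.$$
Let $\Gamma$ be the convex cone of smooth functions $\gamma(x,v)\geq0$ such that
$$v\cdot\nabla_x\gamma=0,\qquad\int v\gamma\,dv=0,$$
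which are supported on lines that meet $B(z,2)$, with $v$ in a compact subset of $\{|v_3|<10^{-3}|v|\}$.

\begin{lemma}\label{cone}
Every linear functional on the sum of the spaces $\cP_{a,k}\subset\cP$ with $a\neq2$ has the form
$$\psi\mapsto\iint\gamma\,U\cdot\nabla_v\psi\,dx\,dv\qquad\text{for some }\gamma\in\Gamma .$$
\end{lemma}

\begin{proof}
These functionals form a convex cone in a space of finite dimension. If it is not the whole space, they are all nonnegative at some $\psi\neq0$. Write $\psi=\sum_{a\neq2}\psi_a$, with $\psi_a$ of degree $a$ in $v$. For a line through $y$ with unit direction $\omega$, $|\omega_3|<10^{-3}$, put
$$I_a=\int_\R U(y+\ell\omega)\cdot\nabla_v\psi_a(y+\ell\omega,\omega)\,d\ell,\qquad I(r)=\sum_ar^{a-1}I_a .$$
Let $r>0$. The measure on this line with weight $1$ at $v=r\omega$ and weight $r$ at $v=-\omega$ has no current. It is a limit of elements of $\Gamma$: one takes the product of a smooth density on lines and a smooth density of signed speeds with mean zero. Hence $I(r)+rI(-1)\geq0$.

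Let $a$ be the largest index with $\psi_a\neq0$. If $a=1$ we get $I_1\geq0$. If $a\geq3$, letting $r\to\infty$ gives $I_a\geq0$. By Lemma \ref{vortices}(i), $\nabla_v\psi_a=0$, which is false.
\end{proof}

\section{The pseudo-solution}

This section is devoted to the following statement.

\begin{proposition}\label{pseudo}
There is $\kappa$ such that the following holds for every $L$ and all large $\lambda$. Let $G=\cO_{\lambda,\lambda}(1)$ be a vector field on $Q$, supported in $|x|\leq\lambda$, which vanishes within distance $1/\lambda$ of $Z$. Then there are a moderate solution $g\geq0$ of \eqref{vlasov} on $Q$ and a smooth function $q$ such that
$$G-\cD[g]-\nabla q$$
is $L$-negligible and vanishes near $Z$. The constants, and the threshold for $\lambda$, depend only on $L$, on $b$ and on the constants in the bounds for $G$.
\end{proposition}

Let $N$ be given by Lemma \ref{exterior}. In this section ``negligible'' means $L$-negligible. The number of iterations in each step depends on $L$, but the exponents that define $\Lambda$, $\Omega$ and $V$ do not. When a step is finished, $g$ denotes the sum of all the solutions constructed so far. In Lemma \ref{beam} we always take $K$ so large that the last error is smaller than the accuracy required.

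\subsection{The force near the singular solution}

Let $\chi$ be a cutoff equal to $1$ on $B(0,3)$ and supported in $B(0,4)$.

\medskip\noindent\textbf{Step 1: times close to $T$.} Take
$$\Lambda=\lambda^A,\qquad\theta=\Lambda^{-7},\qquad\Omega=1/\theta,\qquad V=\Lambda^3 .$$
Let $\zeta(t)=\cO(1)$ be equal to $1$ for $t\geq T-\theta$ and to $0$ for $t\leq T-2\theta$. Suppose that $E=\cO(\varepsilon)$ on $[0,T]\times B$, and that $\zeta E$ vanishes for $|x|\leq c/\lambda$. This holds for $E=G$.

Extend $\chi\zeta E$ in time, so that it lives on a time interval of length $3\theta$. Split it with a fixed homogeneous partition of unity in $x$. Each piece is supported in $\{x\cdot n\geq c'/\lambda\}$ for all $n$ in an open set of unit vectors. The vectors orthogonal to such $n$ span $\R^3$. So $\chi\zeta E$ is a finite sum of fields $he_1$, each in its own frame, with $h=\cO(\varepsilon)$ supported in $\{x_3\geq c'/\lambda\}$.

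For each of them let $H=-\int_{-\infty}^th$, cut off after $t=1$. Then $H=\cO(\theta\varepsilon)$. Apply Lemma \ref{beam} with $c_0=1$ and $I_0=[-1,2]$, and then Lemma \ref{deflect} with $\delta=1/\lambda$. The beams have mass $\Lambda^4\theta\varepsilon$. Their sum $g_E\geq0$ solves \eqref{vlasov}, and on $[0,T]\times B$
$$E':=\chi\zeta E-\cD[g_E]=\cO(\varepsilon/\Lambda).$$
Moreover $E'$ vanishes for $|x|\leq c''/\lambda$, so we can repeat the operation.

Starting from $E_0=G$ we obtain $E_1,\dots,E_k$. On $[0,T]\times B(0,3)$,
$$G-\cD[g]=\sum_{i<k}(1-\zeta)E_i+E_k .$$
For $k$ large, $\chi E_k$ is negligible. The sum is $\cO(1)$ and vanishes for $t\geq T-\theta$.

\medskip\noindent\textbf{Step 2: earlier times.} Now take $\Lambda=\Omega=\theta^{-A}$ and $V=\Lambda^7$. Suppose that $E=\cO(\varepsilon)$ on $[0,T]\times B$ vanishes for $t\geq t_1$, where $t_1\leq T-\theta/2$. Write
$$\chi E=\nabla q+\curl\Psi,\qquad q=\Delta^{-1}\operatorname{div}(\chi E),\quad\Psi=-\Delta^{-1}\curl(\chi E).$$
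Then $q,\Psi=\cO(\varepsilon)$. In a positively oriented frame, $\curl(he_3)=J_{-h}$ with $c_2=1$. We apply Lemma \ref{beam} to the three components of $\chi\Psi$, with $I_0=[-1,t_1]$, and then Lemma \ref{deflect} with $\delta=\theta$. The beams have mass $\Lambda^4\varepsilon/V$. Their sum $g_E\geq0$ satisfies
$$E':=\curl(\chi\Psi)-\cD[g_E]=\cO(\varepsilon/\Lambda)\quad\text{on }[0,T]\times B .$$
On $B(0,3)$ we have $E-\cD[g_E]=\nabla q+E'$, and $E'$ vanishes for $t\geq t_1+3/\Lambda$.

We start from the sum left by Step 1, with $t_1=T-\theta$. Since $1/\Lambda\leq\theta^2$, the operation can be repeated any fixed number of times when $\lambda$ is large. We conclude that
\begin{equation}\label{near}
G-\cD[g]=\nabla q+\text{negligible}\qquad\text{on }[0,T]\times B(0,3),
\end{equation}
where $q$ is the restriction of a moderate function and vanishes near $Z$.

\subsection{The moments}

For $\psi\in\cP$ define
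$$M[g](\psi)=\iint\psi\,g\,dx\,dv,\qquad\Sigma[g](\psi)=\iint g\,b\cdot\nabla_v\psi\,dx\,dv .$$
The operator $D=v\cdot\nabla_x$ maps $\cP_{a,k}$ to $\cP_{a+1,k-1}$. For a solution of \eqref{vlasov},
\begin{equation}\label{moments}
\frac d{dt}M(\psi)=M(D\psi)+\Sigma(\psi),\qquad\int x^\beta\cD_i[g]\,dx=M(v_ix^\beta)-(1-t)\Sigma(v_ix^\beta).
\end{equation}
We first decide which values these functionals should take.

\begin{lemma}\label{targets}
There are linear functionals $\bar M(t)$, $\bar\Sigma(t)$ on $\cP$ which satisfy \eqref{moments} with $G$ in place of $\cD[g]$. For monomials $\psi\in\cP_{a,k}$,
$$\bar M(\psi)=\cO_{\lambda,\lambda}(\lambda^{2(a+k)+3}),\qquad\bar\Sigma(\psi)=\cO_{\lambda,\lambda}(\lambda^{7a}).$$
\end{lemma}

\begin{proof}
Each total degree $n=a+k$ is treated separately. Put $m_{i\beta}=\int x^\beta G_i\,dx=\cO(\lambda^{|\beta|+3})$.

If $n\leq2$, let $\bar M(v_ix^\beta)=-(1-t)^{-1}\int_0^tm_{i\beta}$, let $\bar M=0$ on $\cP_{2,0}$, and let $\bar\Sigma=\frac d{dt}\bar M$.

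If $n\geq3$, start with $\bar M(v_ix^\beta)=m_{i\beta}$. For the inner product $\langle\psi,\psi'\rangle=\psi(\p)\psi'(0)$, the adjoint of $D$ is $x\cdot\nabla_v$, and $D^*D-DD^*=k-a$ on $\cP_{a,k}$. So $D$ is injective on $\cP_{a,k}$ when $k>a$. As long as $k>a$, we put $\bar\Sigma=0$ on $\cP_{a,k}$, and we define $\bar M$ on $\cP_{a+1,k-1}$ so that $\bar M(D\psi)=\frac d{dt}\bar M(\psi)$. On the first space with $k\leq a$ we put $\bar\Sigma=\frac d{dt}\bar M$. On the later ones both functionals are zero.

Each time derivative costs a factor $\lambda$, so both functionals are $\cO(\lambda^{2n+3})$. Since $\bar\Sigma$ vanishes unless $n\leq2a$, the lemma follows.
\end{proof}

Let $\cP'\subset\cP$ be the complement of $|v|^2$ obtained by keeping only the traceless quadratic forms in $\cP_{2,0}$. We call $r=\bar\Sigma-\Sigma[g]$ the \emph{moment defect}.

\medskip\noindent\textbf{Step 3: the force on the vortices and the moment defect.} Choose a moderate $\Lambda=\Omega$ so large that $G-\cD[g]=\cO(\Lambda)$, and that $r(\psi)=\cO(\Lambda^a)$ for $\psi$ of degree $a$ in $v$. This can be done with an exponent independent of $N$. Indeed, we have Lemma \ref{targets}, the solution $g$ is moderate and vanishes within $\lambda^{-\kappa}$ of $Z$, and $b$ is supported in $B$. Put $V=\Lambda^7$ and $W=\Lambda^9$.

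Suppose that on $[0,T]\times B(z,3)$ the field $G-\cD[g]$ is a gradient plus $E$, and that
\begin{equation}\label{state}
E=\cO(\varepsilon)\ \text{ on }[0,T]\times B,\qquad r(\psi)=\cO(\varepsilon W^{a-2})
\end{equation}
for $\psi$ in a fixed basis of $\cP'$ adapted to the spaces $\cP_{a,k}$. Initially this holds with $\varepsilon=W^2$. We will improve $\varepsilon$ to $\varepsilon/\Lambda$ by adding two families of beams. Neither family meets $B(0,3)$, so Lemma \ref{deflect} applies with $\delta=1$, and \eqref{near} is preserved.

\emph{The first family.} Let $\chi_z=\chi(\cdot-z)$ and write $\chi_zE=\nabla q+\curl\Psi$ as in Step 2. If $\psi$ has degree $2$ in $v$, then $\nabla_v\psi$ is linear in $v$, so that
$$\Sigma[g](\psi)=\int b\cdot\nabla_v\psi(x,j[g])\,dx .$$
By Lemma \ref{vortices}(ii) and duality, there is a harmonic polynomial $q_2(t,x)$, of degree bounded in terms of $N$, such that
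$$(1-t)^{-2}\int U\cdot\nabla_v\psi(x,\curl\Psi+\nabla q_2)\,dx=r(\psi)$$
for all $\psi\in\cP'$ of degree $2$ in $v$. Its coefficients are $\cO(\varepsilon)$, as one sees by integrating the curl by parts.

Write $\nabla q_2=\curl\Psi_2$, with $\Psi_2$ a polynomial. Decompose $\chi_z(\Psi+\Psi_2)=\sum_{i=1}^3h_in_i$, where $n_1,n_2,n_3$ are independent unit vectors within an angle $1/100$ of the vertical. Apply Lemma \ref{beam} to $-h_i$, with $c_2=1$, in a frame whose third vector is $n_i$, and then apply Lemma \ref{deflect}. Over $B'$ these beams stay in $x\cdot n_i>90$. They have mass $\Lambda^4\varepsilon/V$ and speeds at most $CW$. On $B$, both their current and their drag equal
$$\curl\big(\chi_z(\Psi+\Psi_2)\big)+\cO(\varepsilon/\Lambda).$$
So the new $E$, and the new defect for $a=2$, are $\cO(\varepsilon/\Lambda)$. For $a\neq2$ the defect has become
$$r(\psi)=\cO(mW^{a-1}),\qquad m:=\Lambda^6\varepsilon/W .$$

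\emph{The second family.} For each monomial $\psi\in\cP$ with $a\neq2$, Lemma \ref{cone} gives $\gamma_\psi^\pm\in\Gamma$ whose functional is $\pm1$ on $\psi$ and $0$ on the other monomials with $a\neq2$. Choose nonnegative $c_\psi^\pm=\cO(m)$, supported in $[-1,2]$, such that on $[0,T]$
$$c_\psi^\pm(t)=Cm\pm\tfrac12(1-t)^2W^{1-a}r(\psi).$$
Then
$$\sum_{\psi,\pm}c_\psi^\pm\Big(t-\frac{x\cdot v}{|v|^2}\Big)\,W^{-3}\,\gamma_\psi^\pm\Big(x,\frac vW\Big)$$
is a beam of mass $m$, with speeds comparable to $W$. We add the solution given by Lemma \ref{deflect}.

On $B'$, replacing the argument of $c^\pm_\psi$ by $t$ changes its value by $\cO(\Lambda m/W)$. After this replacement the current is zero, and the contribution to $\Sigma(\psi)$ is exactly $r(\psi)$ for $a\neq2$. By \eqref{defl}, the defect for $a\neq2$ is now
$$\cO(\Lambda mW^{a-2})=\cO(\Lambda^{-2}\varepsilon W^{a-2}).$$
The current and the drag of this family are $\cO(\Lambda m)=\cO(\Lambda^{-2}\varepsilon)$ on $B$. Thus \eqref{state} holds with $\varepsilon/\Lambda$.

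After sufficiently many iterations, $r(\psi)$ is negligible for all $\psi\in\cP'$, and \eqref{near} holds on $B(z,3)$ too. The remaining defect $r(|v|^2)$ is moderate. We cut off $q$ and the negligible terms outside the balls of radius $2$, and arrive at
\begin{equation}\label{split}
G-\cD[g]=\nabla q+G'+\text{negligible}\qquad\text{on }Q .
\end{equation}
Here $q$ and $G'$ are moderate, $q$ is supported in $B$, and $G'=0$ on $B(0,2)\cup B(z,2)$.

\subsection{The force away from the fluid}

From now on we only add free solutions that never meet the support of $b$. They solve \eqref{vlasov}, their drag equals their current, and they do not change $\Sigma$.

\medskip\noindent\textbf{Step 4: the rest of $B(0,450)$.} Every point outside $B(0,2)\cup B(z,2)$ lies on a plane that misses the closures of $B(0,1)$ and $B(z,1)$. Indeed, all normals within $60^\circ$ of the direction to the nearer centre give planes that miss the nearer ball, and the farther ball excludes only a narrow belt of normals.

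Let $\chi_B$ be a cutoff equal to $1$ on $B(0,450)$ and supported in $B$. By compactness, and arguing as in Step 1, we write $\chi_BG'$ as a finite sum of fields $he_1$. Each is supported in a slab $\{x_3\in I_3\}$ at a fixed positive distance from both unit balls. Take a moderate $\Lambda=\Omega$ such that $G'=\cO(\Lambda)$. Apply Lemma \ref{beam} to $H=-\int_{-\infty}^th$, cut off after $t=1$, with $c_0=1$, $V=\Lambda^3$ and $I_0=[-1,2]$. On $B$ the total current is $\chi_BG'$, up to an error $\cO(\lambda^{\kappa-K})$. So \eqref{split} now holds with $G'=0$ on $B(0,450)$.

\medskip\noindent\textbf{Step 5: the exterior.} Choose a moderate $R\geq\lambda^2$ such that $g$ is supported in $|x|+|v|\leq R$. On monomials of degree $n$, the functional $\bar M(0)-M[g](0)$ is at most $C\lambda^\kappa R^n$. Hence there is a moderate free solution $g'$, of either sign, with initial data in $|x-10Re_1|+|v|\leq R$, such that $M[g+g']=\bar M$ on $\cP$ at $t=0$. It stays in $|x|\geq8R$. Replacing $G'$ by $G'-j[g']$, we have \eqref{split} for $g+g'$.

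By \eqref{moments}, the functional $e=\bar M-M[g+g']$ satisfies
$$\frac d{dt}e(\psi)=e(D\psi)+r(\psi),\qquad e|_{t=0}=0,$$
and
$$\int x^\beta\big(G-\cD[g+g']\big)_i\,dx=e(v_ix^\beta)-(1-t)r(v_ix^\beta).$$
The operator $D$ preserves the total degree, and $D(v_ix_l)=v_iv_l$. It follows that all the moments of $G-\cD[g+g']$ of order less than $N$ are negligible, apart from a moderate term $c(t)\delta_{il}$ in the moment of the $i$-th component against $x_l$.

This term can be absorbed in the pressure. Take a moderate $q'$, supported in $B(1000e_1,1)$, with
$$\int(q+q')\,dx=-c(t),\qquad\int x^\beta(q+q')\,dx=0\quad\text{for }0<|\beta|<N .$$
By \eqref{split}, all the moments of $G'-\nabla q'$ of order less than $N$ are negligible. We make them zero by subtracting a negligible field supported in the same ball. Lemma \ref{exterior} then provides a moderate free solution $g''$, which vanishes for $|x|\leq200$, such that
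$$G-\cD[g+g'+g'']-\nabla(q+q')\quad\text{is negligible}.$$

It remains to make the solution nonnegative. Let $R'$ be a moderate number such that $g'(0)$ and $g''(0)$ are supported in $|x|+|v|\leq R'$. Mollify the indicator function of
$$\big\{(x,v):\ |x|+|v|\leq R'+2,\quad|x+tv|\geq150\ \text{ for all }t\in[0,T]\big\}$$
with a nonnegative radial kernel supported in the unit ball of $\R^6$. Let $g^{\rm rad}$ be the free solution with this initial datum. It equals $1$ on the support of $g'+g''$, and it does not meet the support of $b$. It is invariant under the action of $O(3)$ on $(x,v)$. So its current is a radial vector field, and hence a gradient. Therefore
$$g+g'+g''+\|g'+g''\|_{L^\infty}\,g^{\rm rad}$$
is a moderate nonnegative solution of \eqref{vlasov} with the required drag. The error vanishes near $Z$, because $G$, all the solutions and all the gradients do. This proves Proposition \ref{pseudo}.\qed

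\section{Blow-up}

Let $\mathcal Y$ be the space of smooth vector fields on $Q$ that vanish to infinite order at $Z$ and have finite norms
$$\|G\|_m=\max_{|\alpha|\leq m}\ \sup_Q\ (1+|x|)^m|\p^\alpha G|,\qquad m\geq0 .$$
For $T'<T$ the field $b$ is smooth and compactly supported on $[0,T']\times\R^3$. So the solution operator of \eqref{vlasov} is continuous on $\mathcal S(\R^6)$ up to time $T'$.

\begin{theorem}\label{linear}
For every $G\in\mathcal Y$ there is a nonnegative $g_0\in\mathcal S(\R^6)$ such that the solution of \eqref{vlasov} with this initial datum satisfies $\curl(\cD[g]-G)=0$ for $0\leq t<T$.
\end{theorem}

\begin{proof}
Let $\eta\in\mathcal S(\R^4)$ have integral $1$ and all its other moments equal to zero, and put $\eta_\lambda=\lambda^4\eta(\lambda\,\cdot)$. Let $\chi_\lambda$ be the product of two rescaled cutoffs, one vanishing within distance $1/\lambda$ of $Z$ and the other for $|x|\geq\lambda$. We take $\chi_\lambda=1$ where the distance to $Z$ exceeds $2/\lambda$ and $|x|\leq\lambda/2$. For $E\in\mathcal Y$, extended in time by a fixed Seeley operator, define
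$$S_\lambda E=\chi_\lambda\,(\eta_\lambda*E).$$
Taylor's formula, at each point for the convolution and at $Z$ for the cutoff, gives
\begin{equation}\label{smoothing}
S_\lambda E=\cO_{\lambda,\lambda}(\|E\|_0),\qquad\|S_\lambda E\|_m\leq C_m\|E\|_m,\qquad\|E-S_\lambda E\|_0\leq C_m\lambda^{-m}\|E\|_m .
\end{equation}
Apply Proposition \ref{pseudo} to $S_\lambda E/\|E\|_0$, with $L$ large in terms of a given integer $l$. We obtain a threshold $\lambda^{(l)}$, independent of $E$, with the following property. For $\lambda\geq\lambda^{(l)}$ there are a solution $g\geq0$ of \eqref{vlasov} and a function $q$ such that $S_\lambda E-\cD[g]-\nabla q\in\mathcal Y$ and
\begin{equation}\label{onestep}
\|S_\lambda E-\cD[g]-\nabla q\|_l\leq\lambda^{-l}\|E\|_0,\qquad|\p^\alpha g(0)|\leq\lambda^{\kappa(1+|\alpha|)}\|E\|_0\quad(|\alpha|\leq l).
\end{equation}
Moreover $g(0)$ is supported in $|x|+|v|\leq\lambda^\kappa$. The constants have been absorbed by increasing $\kappa$ by one.

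Let $\lambda_n=\lambda_0^{2^n}$, with $\lambda_0\geq\max(2,\lambda^{(1)})$. Choose $l_n\to\infty$ so slowly that $\lambda_n\geq\lambda^{(l_n)}$. Put $E_0=G$. Given $E_n$, let $g^{(n)}$ and $q^{(n)}$ be given by \eqref{onestep} with $\lambda=\lambda_n$ and $l=l_n$, and set
$$E_{n+1}=E_n-\cD[g^{(n)}]-\nabla q^{(n)}\in\mathcal Y .$$
Fix $m$. As soon as $l_n\geq m$, \eqref{smoothing} and \eqref{onestep} give
$$\|E_{n+1}\|_m\leq(C_m+2)\|E_n\|_m,\qquad\|E_{n+1}\|_0\leq(C_m+1)\lambda_n^{-m}\|E_n\|_m .$$
Thus $\|E_n\|_m$ grows at most geometrically, and $\|E_n\|_0$ tends to zero faster than any power of $\lambda_n$. By \eqref{onestep}, the series $g_0=\sum_ng^{(n)}(0)$ converges in $\mathcal S(\R^6)$, and its sum is nonnegative. Finally we let $n\to\infty$ in the identity
$$\curl\Big(G-\sum_{i<n}\cD[g^{(i)}]\Big)=\curl E_n .\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorems \ref{realize} and \ref{main}]
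Let $U$ be the field of Lemma \ref{vortices}, written in the original variables, and let $u=u_*+U$. The supports of $u_*$ and $U$ are disjoint. So $u$ solves \eqref{NS} with the force
$$\tilde F=F+U\cdot\nabla U-\Delta U .$$
This force is smooth and compactly supported, and by (b) it vanishes to infinite order at $(1,0)$. In the variables of Section 2.1, $e^t\tilde F$ becomes an element $G$ of $\mathcal Y$.

Apply Theorem \ref{linear} and undo the change of variables. We obtain a smooth solution $f\geq0$ of the first equation of \eqref{VNS} on $[0,1)$, with values in $\mathcal S(\R^6)$, such that $\int(v-u)f\,dv-\tilde F$ is curl-free. This field is therefore equal to $\nabla q$, with $q$ smooth and rapidly decreasing in $x$. Then $(u,\,p_*+q,\,f)$ solves \eqref{VNS}, which proves Theorem \ref{realize}.

If $u_*$ is the solution of Theorem A, then $u(0)\in C_c^\infty$ and $\|u(t)\|_{L^\infty}\geq\|u_*(t)\|_{L^\infty}$ is unbounded as $t\to1$. This proves Theorem \ref{main}.
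\end{proof}

\end{document}
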